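\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introdefn}[introthm]{Definition}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{defn}[lem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bfG}{\mathbf G}
\newcommand{\bfH}{\mathbf H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
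\newcommand{\Sc}{\mathcal S}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\AV}{\operatorname{AV}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{A criterion for finite multiplicities in branching problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Branching, multiplicity, associated variety, wave-front set, Poisson bracket, real spherical space, polynomial identity.}
\subjclass[2020]{22E46, 22E45, 14L30}

\begin{abstract}
Let $H$ be a reductive subgroup of a real reductive group $G$, and let $\pi$ be an irreducible admissible representation of $G$. We prove that $\pi|_H$ has finite multiplicities if and only if the $H$-invariant polynomials on $\fg^*$ Poisson commute along the associated variety of $\pi$. For linear $G$, an equivalent condition is that every element of the wave-front set of $\pi$ with nilpotent restriction to $\fh$ is $H$-unstable.
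\end{abstract}

\maketitle

\section{Introduction}

Let $\bfH\subset\bfG$ be connected reductive algebraic groups defined over $\R$, with complex Lie algebras $\fh\subset\fg$. Let $G$ be a finite cover of an open subgroup of $\bfG(\R)$, and let $H$ be an open subgroup of the preimage of $\bfH(\R)$. Fix a maximal compact subgroup $K\subset G$ whose Cartan involution preserves $H$, and put $K_H:=K\cap H$.

Let $\cM(G)$ be the category of Casselman--Wallach representations of $G$. For $\pi\in\cM(G)$ we write $\pi_K$ for its Harish-Chandra module, $\AV(\pi)\subset\fg^*$ for the associated variety of $\pi_K$, and $\WF(\pi)$ for its wave-front set, viewed as a set of real points of $\fg^*$. We say that $\pi|_H$ has \emph{finite multiplicities} if $\dim\Hom_H(\pi,\tau)<\infty$ for all $\tau\in\cM(H)$.

\begin{introdefn}
\begin{enumerate}[(i)]
\item An element $\xi\in\fg^*$ is \emph{$H$-unstable} if $0$ lies in the closure of $\bfH\cdot\xi$.
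\item A subset $\Xi\subset\fg^*$ is \emph{$H$-proper} if every $\xi\in\Xi$ for which $\xi|_\fh$ is nilpotent is $H$-unstable.
\end{enumerate}
\end{introdefn}

Our main result decides finiteness of multiplicities for each irreducible representation separately. Let $\fz(\fh)$ denote the center of $\cU(\fh)$.

\begin{introthm}[\S\ref{subsec:main}]\label{thm:main}
For an irreducible $\pi\in\cM(G)$ the following are equivalent.
\begin{enumerate}[(a)]
\item\label{it:fin} $\pi|_H$ has finite multiplicities.
\item\label{it:Pois} For all $f,f'\in S(\fg)^{\bfH}$, the Poisson bracket $\{f,f'\}$ vanishes on $\AV(\pi)$.
\item\label{it:AV} $\AV(\pi)$ is $H$-proper.
\item\label{it:fg} Every $K_H$-isotypic component of $\pi_K$ is finitely generated over $\fz(\fh)$.
\item\label{it:alg} $\dim\Hom_{\fh,K_H}(\pi_K,\tau_{K_H})<\infty$ for all $\tau\in\cM(H)$.
\end{enumerate}
If $G\subset\bfG(\R)$, they are also equivalent to
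\begin{enumerate}[(a)]\setcounter{enumi}{5}
\item\label{it:WF} $\WF(\pi)$ is $H$-proper.
\end{enumerate}
\end{introthm}

The representation $\pi$ need not be unitary, and $H$ need not be symmetric or spherical. The main point is that the geometric conditions are \emph{necessary}. To prove this one has to produce many continuous $H$-maps out of an arbitrary $\pi$.

We do so by decomposing the restrictions to $H$ of matrix coefficients of $\pi$ into holomorphic families of maps to principal series of $H$ (Theorem \ref{thm:fam}). If all multiplicities are finite, then in each family they are bounded on a large set of parameters. This forces a polynomial identity on the action of $\cU(\fg)^{\bfH}$. We choose an identity whose symbol is a power of $\{f,f'\}$.

\begin{introcor}[\S\ref{subsec:app}]\label{cor:stab}
Let $\pi\in\cM(G)$ be irreducible, and suppose that $\pi|_H$ has finite multiplicities.
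\begin{enumerate}[(i)]
\item The same holds for the contragredient $\widetilde\pi$, and for every $\pi'\in\cM(G)$ with $\AV(\pi')\subset\AV(\pi)$.
\item For each $K_H$-type $\sigma$, the numbers $\dim\Hom_H(\pi,\tau)$ are bounded as $\tau$ ranges over the irreducible representations that contain $\sigma$.
\item $\dim\Ext^j_{\fh,K_H}(\pi_K,\tau_{K_H})<\infty$ for all $\tau\in\cM(H)$ and all $j$.
\end{enumerate}
\end{introcor}

\subsection{Degenerate principal series}
Here we assume $G\subset\bfG(\R)$. Let $P\subset G$ be a parabolic subgroup, and let $\Xi_P\subset\fg^*$ be the union of the $G$-conjugates of the set of real functionals that vanish on $\fp$. This is the wave-front set of $\Ind_P^G\sigma$ for every non-zero finite-dimensional $\sigma$, see \cite{BV}. Let $Q$ be a minimal parabolic subgroup of $H$.

\begin{introcor}[\S\ref{subsec:app}]\label{cor:deg}
The following are equivalent.
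\begin{enumerate}[(i)]
\item $Q$ has an open orbit on $G/P$.
\item $Q$ has finitely many orbits on $G/P$.
\item $\pi|_H$ has finite multiplicities for every $\pi\in\cM(G)$ with $\WF(\pi)\subset\Xi_P$.
\end{enumerate}
They hold as soon as $\pi|_H$ has finite multiplicities for one irreducible $\pi$ with $\WF(\pi)=\Xi_P$.
\end{introcor}

Our geometric results also apply to the Schwartz space $\Sc(G/H)$.

\begin{introthm}[\S\ref{subsec:app}]\label{thm:hom}
Suppose that $H$ has finitely many orbits on $G/P$. Let $\pi\in\cM(G)$ satisfy $\WF(\pi)\subset\Xi_P$. Then $\dim\Hom_H(\pi,F)<\infty$ for every finite-dimensional representation $F$ of $H$, and $\dim\Hom_G(\Sc(G/H),\pi)<\infty$.
\end{introthm}

Only real orbits are counted here. Tauchi \cite{Tau} showed that the statement is false for some non-reductive $H$.

\subsection{Background and motivation}
Kobayashi and Oshima \cite{KO} proved that \emph{all} irreducible representations of $G$ restrict to $H$ with finite multiplicities if and only if $(G\times H)/\Delta H$ is real spherical. Such pairs are rare, whereas small representations have finite multiplicities for many more subgroups. The problem of describing the triples $(G,H,\pi)$ for which this happens is part of Kobayashi's program \cite{KobProg}.

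Aizenbud and Gourevitch \cite{AG} gave a sufficient condition for finite multiplicities in $\Sc(X)$, in terms of the associated variety of the annihilator of $\pi$, and applied it to branching. The first of their open questions asks for a condition that is necessary as well. Theorem \ref{thm:main} answers this question for branching to reductive subgroups. By Frobenius reciprocity this is the case $X=G/Q$, with all equivariant bundles allowed. The answer involves $\AV(\pi)$ and cannot be expressed through the annihilator, as the second example below shows.

\subsection{Examples}
Let $G=H\times H$ be linear, with $H$ embedded diagonally. Theorem \ref{thm:main} says that $\pi_1\widehat\otimes\pi_2$ has finite multiplicities exactly when any $\xi_1\in\WF(\pi_1)$ and $\xi_2\in\WF(\pi_2)$ with nilpotent sum lie in the nilradical of a common parabolic subalgebra.

Let $H=\mathrm{SL}_2(\R)$ be diagonal in $G=H^3$, and let $\pi$ be a product of three discrete series representations. If all three are holomorphic, then $\WF(\pi)$ is a product of three forward light cones. A sum of vectors in the forward cone is nilpotent only if they are proportional, so the multiplicities are finite. If exactly one factor is anti-holomorphic, the sum can be nilpotent while the other two vectors are independent. Hence some multiplicity is infinite. The two representations can be chosen with the same annihilator.

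Let $H=\mathrm{Mp}_{2n}(\R)\subset G=\mathrm{Mp}_{2n+2}(\R)$, and let $\pi$ be the even Weil representation. Then $\AV(\pi)\cap\fh^\perp$ contains non-zero $H$-fixed vectors, and accordingly the Weil representations of $H$ occur with infinite multiplicity. However $\Hom_H(\pi,F)=0$ for all finite-dimensional $F$. Thus it is essential that $\tau$ runs over all of $\cM(H)$ in condition (\ref{it:fin}).

\subsection{Related results}
For compact $H$, finite multiplicities mean $H$-admissibility, and the criterion is due to Kobayashi \cite{KobII,KobAdm}. Theorem \ref{thm:main} is a common extension of this case and of the branching theorem of \cite{KO}. The implication (\ref{it:AV})$\Rightarrow$(\ref{it:fg}) is elementary, and follows the graded method of Yamashita \cite{Yam}. For spherical $\bfH$, finiteness of the algebraic $\Ext$ spaces was proved by Kitagawa and by Li, see \cite{Li}.

\emph{Bounded} multiplicities are better understood, see \cite{KobBdd,Kit1}. Kitagawa \cite{Kit1} characterizes them by polynomial identities for $\cU(\fg)^{\bfH}$ modulo the annihilator, and by coisotropy of the action of $\bfH$ on the associated variety of the annihilator. The idea of passing from multiplicities to Poisson brackets through polynomial identities is taken from there. In our setting there is no uniform bound, and an identity holds only on one finite-dimensional subspace of $\pi_K$ at a time. This is why $\AV(\pi)$ replaces the variety of the annihilator. The support of the $\fz(\fh)$-action, which we use in \S\ref{sec:fam}, is studied in \cite{Kit2}.

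In Corollary \ref{cor:deg}, the implication (iii)$\Rightarrow$(i) is essentially \cite[Corollary 6.8]{KobShin}. The conclusions of (iii) and of Theorem \ref{thm:hom} were obtained in \cite{AG} assuming that the number of \emph{complex} orbits is finite.

\subsection{Open questions}
The question of \cite{AG} remains open for general $X$. In particular, we do not treat arbitrary non-reductive subgroups. It would also be interesting to have a criterion in the opposite direction, where $\tau$ is fixed and $\pi$ varies.

\subsection{Structure of the paper}
In \S\ref{sec:geo} we relate instability to Poisson brackets, and compare its real and complex versions. In \S\ref{sec:fam} we construct the holomorphic families. In \S\ref{sec:rep} we prove the statements of the introduction.

\section{Geometry}\label{sec:geo}

\subsection{Preliminaries and notation}
Gothic letters denote complexified Lie algebras, and the subscript $0$ marks real forms. Write the Cartan decompositions as $\fg=\fk\oplus\fs$ and $\fh=\fk_H\oplus\fs_H$. Identify $\fg^*$ with $\fg$ by an invariant form $\langle\,,\rangle$ that is positive on $\fs_0$, negative on $\fk_0$, and makes them orthogonal. Restriction to $\fh$ becomes orthogonal projection.

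An element is $H$-unstable if and only if all homogeneous $\bfH$-invariant polynomials of positive degree vanish on it. Let $\cN\subset\fg$ be the nilpotent cone. By the Jacobson--Morozov theorem every $\xi\in\cN$ lies in $[\fg,\xi]$, and hence
\begin{equation}\label{=cent}
\langle X,\xi\rangle=0\quad\text{whenever }[X,\xi]=0.
\end{equation}

Given a finite-dimensional $K$-stable generating subspace $W$ of a Harish-Chandra module $V$, filter $V$ by the subspaces $\cU_j(\fg)W$. Then $\gr V$ is a finitely generated $S(\fs)$-module. Its support is the associated variety, which lies in $\cN\cap\fs$, see \cite{Vog}.

\subsection{Unstable elements}
The first lemma is close in spirit to the results of Losev \cite{Los} on fibers of invariant moment maps.

\begin{lem}\label{lem:Pois}
Let $\Xi\subset\cN$, and suppose that $\{f,f'\}$ vanishes on $\Xi$ for all $f,f'\in S(\fg)^{\bfH}$. Then $\Xi$ is $H$-proper.
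\end{lem}
\begin{proof}
Let $\xi\in\Xi$ have nilpotent restriction. Choose $\eta$ in the closed orbit contained in $\overline{\bfH\xi}$. Then $\eta$ and $e:=\eta|_\fh$ are nilpotent. All brackets of invariants vanish at $\eta$, since they are themselves invariant. The stabilizer $\mathbf S$ of $\eta$ in $\bfH$ is reductive.

Let $\mathcal I$ be the ideal of $\bfH\eta$. The map $\mathcal I^{\bfH}\to(\m�athcal I/\mathcal I^2)^{\bfH}$ is onto because $\bfH$ is reductive. So every $\mathbf S$-invariant functional on $\fg/[\fh,\eta]$ is the differential at $\eta$ of an invariant polynomial.

Let $f$ be a homogeneous invariant of degree $d>0$, and let $\nabla f\in\fg$ be its gradient at $\eta$. The vector $[\nabla f,\eta]$ is fixed by $\mathbf S$. It is killed by $df'$ for every invariant $f'$, because $\{f,f'\}(\eta)=0$. Therefore $[\nabla f,\eta]=[X,\eta]$ for some $X\in\fh$. Invariance of $f$ gives $[\nabla f,\eta]\in\fh^\perp$, so $[X,e]=0$. Applying \eqref{=cent} in $\fg$ and in $\fh$, we get
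$$d\cdot f(\xi)=d\cdot f(\eta)=\langle\nabla f,\eta\rangle=\langle\nabla f-X,\eta\rangle+\langle X,e\rangle=0.\qedhere$$
\end{proof}

\begin{lem}\label{lem:isot}
Let $M$ be a finitely generated $S(\fs)$-module with a compatible locally finite action of $K_H$. If the support of $M$ consists of $H$-unstable elements, then the $K_H$-isotypic components of $M$ are finite-dimensional.
\end{lem}
\begin{proof}
We first check that an $H$-unstable $\xi\in\fs$ is unstable for the complexification of $K_H$. Let $\eta$ be a vector of minimal norm in the closure of its orbit under that group. By the Kempf--Ness theorem \cite{KN}, $[\eta,\bar\eta]$ is orthogonal to $\fk_H$. It lies in $\fk$, so it is orthogonal to all of $\fh$. By the same theorem $\bfH\eta$ is closed. As $\eta$ is $H$-unstable, $\eta=0$.

Thus the elements of $S(\fs)^{K_H}$ without constant term act nilpotently on $M$. Each isotypic component is finitely generated over $S(\fs)^{K_H}$ by Hilbert's theorem, and the lemma follows.
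\end{proof}

\subsection{Real and complex instability}
The Kostant--Sekiguchi correspondence matches the $G$-orbits in $\cN\cap\fg_0$ with the $K_\C$-orbits in $\cN\cap\fs$. It preserves closure relations \cite{BS}.

\begin{prop}\label{prop:KS}
Let $\Xi_\R\subset\cN\cap\fg_0$ and $\Xi_\theta\subset\cN\cap\fs$ be corresponding closed unions of orbits.
\begin{enumerate}[(i)]
\item $\Xi_\R\cap\fh^\perp$ consists of $H$-unstable elements if and only if $\Xi_\theta\cap\fh^\perp$ does.
\item $\Xi_\R$ is $H$-proper if and only if $\Xi_\theta$ is.
\end{enumerate}
\end{prop}

For the proof we recall the hyperk\"ahler description of the correspondence. Let $\fg_c:=\fk_0\oplus i\fs_0$. Consider the solutions $T=(T_1,T_2,T_3):[0,\infty)\to\fg_c^3$ of Nahm's equations $T_1'=-[T_2,T_3]$ (and cyclic permutations) that tend to $0$ at infinity. Put
$$\xi_j(T):=T_{j+1}(0)+iT_{j+2}(0)\quad(j\bmod3),\qquad\rho(T):=\int_0^\infty|T_1(t)|^2dt.$$
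We use the following facts.
\begin{itemize}
\item Each $\xi_j$ is a bijection from the set of solutions onto $\cN$, see \cite{Kro}.
\item The solutions with $T_1\in\fk_0$ and $T_2,T_3\in i\fs_0$ are mapped by $\xi_1$ onto $\cN\cap\fs$, and by $\xi_3$ onto $\cN\cap\fg_0$. The resulting bijection induces the Kostant--Sekiguchi correspondence \cite{Ver}.
\item On each complex nilpotent orbit, $\rho$ is a multiple of the hyperk\"ahler potential, and the moment map of the compact form is a multiple of $T(0)$, see \cite{Kro,HKLR,Bry}. In particular, view $\rho$ as a function of $\xi_j$ and let $X\in\fg_c$. Then $s\mapsto\rho(e^{isX}\cdot\xi_j)$ is smooth and convex, and its derivative at $0$ is a fixed non-zero multiple of $\langle T_j(0),X\rangle$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:KS}]
We first note that $\rho\asymp|\xi_j|$. The functions $|T_j|^2$ have equal derivatives and tend to $0$, so they coincide. Call this function $y$. Then $y''=2\sum_{j<k}|[T_j,T_k]|^2$. The element $T_2(t)+iT_3(t)$ is nilpotent, and a non-zero nilpotent element does not commute with its adjoint. By compactness $y''\asymp y^2$. Hence $|y'|\asymp y^{3/2}$, and $\rho\asymp y(0)^{1/2}\asymp|\xi_j|$.

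(i) Suppose that $\Xi_\R\cap\fh^\perp$ contains an element that is not $H$-unstable. The closure of its $H$-orbit contains a closed $H$-orbit, which is non-zero. On it $\rho$ attains a minimum, say at $\xi_3(T)$. Then $T_3(0)\perp\fs_H$, and so $T_3(0)\in\fh^\perp$. Also $T_1(0),T_2(0)\in\fh^\perp$, since $\xi_3(T)\in\fh^\perp$.

It follows that $\xi_1(T)\in\Xi_\theta\cap\fh^\perp$. Since $T_1(0)\in\fh^\perp$, this point is critical for $\rho$ on its $\bfH$-orbit. By convexity and the polar decomposition of $\bfH$, it is a minimum. Thus the orbit stays away from $0$, and $\xi_1(T)$ is not $H$-unstable. For the converse, exchange the roles of $\xi_1$ and $\xi_3$, and minimize over the complexification of $K_H$.

(ii) Apply (i) to the diagonal subgroup $H\subset G\times H$, multiplying $\Xi_\R$ and $\Xi_\theta$ by the nilpotent cones of $\fh_0$ and of $\fs_H$ respectively. The pair $(\xi,-\xi|_\fh)$ is unstable if and only if $\xi$ is.
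\end{proof}

\begin{lem}\label{lem:orb}
If $H$ has finitely many orbits on $G/P$, then $\Xi_P\cap\fh^\perp$ consists of $H$-unstable elements.
\end{lem}
\begin{proof}
Let $\mu:T^*(G/P)\to\fg_0^*$ be the moment map. Its image is $\Xi_P$. The set $\Lambda:=\mu^{-1}(\fh^\perp)$ is the union of the conormal bundles to the $H$-orbits. It is thus a finite union of conic semi-algebraic Lagrangian submanifolds.

Let $f$ be a real homogeneous invariant of positive degree. The Hamiltonian flow of $f\circ\mu$ preserves $\mu|_\fh$, and hence preserves $\Lambda$. So at the smooth points of $\Lambda$ its vector field is tangent to $\Lambda$. As $\Lambda$ is Lagrangian, $d(f\circ\mu)$ restricts to zero there. By homogeneity and continuity, $f\circ\mu=0$ on $\Lambda$.
\end{proof}

\section{Holomorphic families of functionals}\label{sec:fam}

\subsection{Preliminaries and notation}
In this section $H\subset G$ is any closed connected subgroup that is stable under the Cartan involution. Fix a maximal abelian subspace $\fa_0\subset\fs_{H,0}$, and put $n:=\dim\fa_0$. For $g\in G$, let $|g|$ be the distance from $K$ to $gK$ in $G/K$.

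Let $\pi\in\cM(G)$, let $\pi^*$ be its continuous dual, and let $V\subset\pi^*$ be the module of $K$-finite functionals. Realizing $\pi$ as the smooth vectors of a Hilbert globalization \cite[Ch.~11]{Wal}, we get a continuous norm on $\pi$ for which all elements of $V$ are bounded, and
\begin{equation}\label{=growth}
\|\pi(g)v\|\le C_0e^{C_0|g|}\|v\|.
\end{equation}

\begin{defn}
A \emph{family} on $\pi$ consists of
\begin{itemize}
\item a minimal parabolic subalgebra $\fq_0\subset\fh_0$ containing $\fa_0$, and a finite-dimensional $\fq$-module $F$;
\item a non-empty connected open subset $\Omega$ of a linear subspace of $\fa^*$;
\item maps $\Phi_\lambda\in\Hom_\fq(F\otimes\C_\lambda,\pi^*)$, for $\lambda\in\Omega$, such that $\langle\Phi_\lambda(x),v\rangle$ is holomorphic in $\lambda$ for all $x\in F$ and $v\in\pi$.
\end{itemize}
We allow $\Omega=\{0\}$. The family \emph{vanishes on} $E\subset\pi$ if all the functionals $\Phi_\lambda(x)$ do.
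\end{defn}

For a vector $y$ in an $\fh$-module, let $d_\fh(y)$ be the Krull dimension of $\fz(\fh)/\Ann(y)$, with $d_\fh(0)=-1$. For a set of vectors, take the maximum. The value of $d_\fh$ on an extension of modules is the larger of its values on the submodule and on the quotient.

Our goal in this section is the following theorem.

\begin{thm}\label{thm:fam}
Let $W\subset V$ be a finite-dimensional $K_H$-stable subspace, and let $r\ge0$ satisfy $d_\fh(W)\le r$. Then there are finitely many families on $\pi$ with the following property. If they all vanish on a closed $H$-stable subspace $E\subset\pi$, then $d_\fh(W|_E)<r$.
\end{thm}

We need some standard properties of $d_\fh$, cf.\ \cite{Kos,Kit2}.

\begin{lem}\label{lem:d}
\begin{enumerate}[(i)]
\item If $F$ is a finite-dimensional semisimple $\fh$-module, then $d_\fh(F\otimes M)\le d_\fh(M)$ for every $\fh$-module $M$.
\item If $M$ is an irreducible $\fg$-module, then $d_\fh$ is constant on $M\setminus\{0\}$.
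\item If $M$ is an $(\fh,K_H)$-module, then $d_\fh(M)\le n$.
\item Let $\fh_1\oplus\fv$ be a Levi decomposition of a parabolic subalgebra of $\fh$. If $y$ is a vector in an $\fh$-module and $\fv^ky=0$ for some $k$, then $d_\fh(y)=d_{\fh_1}(y)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The diagonal action of $\fz(\fh)$ factors through $(\End F\otimes\cU(\fh))^\fh$. This algebra is a finitely generated module over its central subalgebra $1\otimes\fz(\fh)$.

(ii) For $y\ne0$, the $\fh$-module $M$ is a quotient of $\cU(\fg)\otimes\cU(\fh)y$, where $\fh$ acts on $\cU(\fg)$ by the adjoint action. Apply (i).

(iii) We may assume $M=\cU(\fh)\otimes_{\cU(\fk_H)}\sigma$ with $\sigma$ finite-dimensional. Then $\fz(\fh)y$ lies in a finite sum of isotypic components. The associated graded space of this sum is finitely generated over $S(\fs_H)^{K_H}$, which has dimension $n$. This bounds the growth of $\fz(\fh)y$.

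(iv) Put $M:=\fz(\fh)\,\cU(\fh_1\oplus\fv)\,y$. Then $d_\fh(M)=d_\fh(y)$, and $d_{\fh_1}(M)=d_{\fh_1}(y)$ by (i). Let $M_j\subset M$ be the subspace killed by $\fv^j$, so that $M_k=M$. The embeddings
$$M_j/M_{j-1}\hookrightarrow\Hom(\fv^{\otimes(j-1)},M_1)$$
commute with $\fh_1$, and with $\fz(\fh)$ acting on $M_1$. So each of the two dimensions takes the same value on $M$ as on $M_1$. On $M_1$, the algebra $\fz(\fh)$ acts through the Harish-Chandra homomorphism $\fz(\fh)\to\fz(\fh_1)$, which is finite.
\end{proof}

\subsection{Asymptotics along rays}
Let $0\ne\nu\in\fa_0$. Write $\fg=\bar\fu\oplus\fl\oplus\fu$ for the decomposition into the negative, zero and positive eigenspaces of $\ad\nu$. Let $L$ be the centralizer of $\nu$ in $G$, and $K_L:=K\cap L$. For $v\in\pi$ put
$$|v|_k:=\|v\|+\sum\|X_1\cdots X_kv\|,$$
where the $X_i$ run over a basis of $\fu$ made of $\fa$-weight vectors.

The next lemma is a form of the asymptotic expansion of Casselman and Wallach, cf.\ \cite[\S15.2]{Wal}. We include the proof because we need this particular seminorm in the remainder.

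\begin{lem}\label{lem:asymp}
Let $N\in\R$. For each $w\in V$ there is a unique $w^{\nu,N}\in\pi^*$ that is a finite sum of generalized eigenvectors of $\nu$ with eigenvalues of real part at most $N$, and satisfies
$$\langle w-w^{\nu,N},\pi(e^{t\nu})v\rangle=o(e^{-Nt})\quad\text{as }t\to+\infty,\text{ for all }v\in\pi.$$
Moreover:
\begin{enumerate}[(i)]
\item For some $k$ and $C_w$, the left-hand side is bounded by $C_we^{-Nt}|v|_k$ for all $t\ge0$.
\item The map $w\mapsto w^{\nu,N}$ commutes with $\fl$, $K_L$ and $\fz(\fh)$.
\item Its image is the module of $K_L$-finite functionals on a quotient $\pi_\nu\in\cM(L)$ of $\pi|_L$. The subspace $\pi_\nu^*\subset\pi^*$ is killed by a power of $\bar\fu$ and by a non-zero polynomial in $\nu$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $f_{w,v}(t):=\langle w,\pi(e^{t\nu})v\rangle$. If $[\nu,X]=\alpha X$, then
\begin{equation}\label{=shift}
f_{Xw,v}(t)=-e^{-\alpha t}f_{w,Xv}(t).
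\end{equation}
By \eqref{=growth} we can therefore choose $k$ such that $f_{w,v}(t)=O(e^{-(N+1)t}|v|_k)$ for all $w\in\fu^kV$.

The quotient $V/\fu^kV$ is a Harish-Chandra module for $L$, see \cite[\S4.3]{Wal}. So it is killed by $p(\nu)$ for a non-zero polynomial $p$. For every $w\in V$ we get
$$p(-d/dt)f_{w,v}=f_{p(\nu)w,v}=O(e^{-(N+1)t}|v|_k).$$
The initial data of $f_{w,v}$ at $t=0$ are $O(\|v\|)$. Solving this differential equation, we write $f_{w,v}$ as the sum of a remainder $O(e^{-N't}|v|_k)$, with $N'>N$, and an exponential polynomial. The latter has exponents $-c$ with $p(c)=0$ and $\re c\le N$, and its coefficients are $O(|v|_k)$.

Such a decomposition is unique. Define $\langle w^{\nu,N},v\rangle$ to be the value of the exponential polynomial at $t=0$. By uniqueness, its value at $t$ is $\langle w^{\nu,N},\pi(e^{t\nu})v\rangle$. This proves existence, uniqueness and (i). Uniqueness also gives (ii), since all the operators in (ii) commute with $e^{t\nu}$.

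The map kills $\fu^kV$, so its image $J$ is a Harish-Chandra module for $L$, killed by $p(\nu)$. For $X\in\bar\fu$ of eigenvalue $-\alpha$, formula \eqref{=shift} gives $X(w^{\nu,N})=(Xw)^{\nu,N-\alpha}$. By \eqref{=growth} there is $N_1$, independent of $w$, such that $w^{\nu,N}=0$ for $N<N_1$. Hence a power of $\bar\fu$ kills $J$.

For $y\in J$ and $v\in\pi$, the function $l\mapsto\langle y,\pi(l)v\rangle$ on $L$ is $K_L$-finite on one side and $\fz(\fl)$-finite, hence analytic. So $J^\perp\subset\pi$ is $L$-stable. The quotient $\pi_\nu:=\pi/J^\perp$ is a smooth Fr\'echet representation of moderate growth, whose $K_L$-finite vectors form the dual Harish-Chandra module of $J$. Thus $\pi_\nu\in\cM(L)$. Finally, $\pi_\nu^*$ is the weak closure of $J$.
\end{proof}

The weights of $\fa_0$ on $\fg$ cut $\fa_0$ into finitely many closed polyhedral cones. Fix a finite set $S\subset\fa_0\setminus\{0\}$ that contains a system of generators of each cone.

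Let $E\subset\pi$ be a closed $H$-stable subspace. We say that a finite-dimensional $W\subset\pi^*$ \emph{decays at rate $N_0$ on $E$} if for each $w\in W$ there is a continuous seminorm $q$ such that
$$|\langle w,\pi(h)v\rangle|\le e^{-N_0|h|}q(v)\quad\text{for all }h\in H,\ v\in E.$$

\begin{lem}\label{lem:decay}
For every $N_0\geq0$ there is $N$ with the following property. Let $W\subset V$ be finite-dimensional and $K_H$-stable. If $W^{\nu,N}$ vanishes on $E$ for all $\nu\in S$, then $W$ decays at rate $N_0$ on $E$.
\end{lem}
\begin{proof}
By the Cartan decomposition of $H$ it suffices to treat $h=e^Y$ with $Y\in\fa_0$. Write $Y$ as a non-negative combination of the generators of a cone containing it. Let $t$ be the largest coefficient, and $\nu$ the corresponding generator. Then $Y':=Y-t\nu$ lies in the same cone, and $|Y|,|Y'|\le C_1t$ for a fixed constant $C_1$.

Every weight of $\fu$ is non-negative on $Y'$. Hence \eqref{=growth} gives $|\pi(e^{Y'})v|_k\le C_0e^{C_0C_1t}|v|_k$, and here the exponent does not depend on $k$. For $v\in E$, apply Lemma \ref{lem:asymp}(i) to the vector $\pi(e^{Y'})v\in E$. We get
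$$|\langle w,\pi(e^Y)v\rangle|\le C_wC_0\,e^{-(N-C_0C_1)t}|v|_k.$$
Take $N:=C_1(C_0+N_0)$.
\end{proof}

\subsection{Fourier transform}
\begin{lem}\label{lem:Four}
For every finite set $\Sigma$ of $K_H$-types there is $N_0$ with the following property. Let $W\subset\pi^*$ be a finite-dimensional $K_H$-stable subspace whose types lie in $\Sigma$.
\begin{enumerate}[(i)]
\item If $W$ decays at rate $N_0$ on $\pi$, then there is a family on $\pi$ such that $W$ vanishes on every closed $H$-stable subspace on which this family vanishes.
\item If $W$ decays at rate $N_0$ on $E$ and $d_\fh(W)<n$, then $W$ vanishes on $E$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Q=MAU$ be a minimal parabolic subgroup of $H$, with $A=\exp\fa_0$ and unipotent radical $U$. An irreducible tempered representation that contains a type from $\Sigma$, or its dual, is a summand of a representation unitarily induced from one of finitely many discrete series of Levi subgroups, twisted by a unitary character. Embed each of these discrete series into a principal series. We obtain $R$ such that every such tempered representation embeds into an unnormalized principal series $I_{\delta,\lambda}=\Ind_Q^H(\delta\otimes\lambda)$ with $|\re\lambda|<R$.

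Suppose that $W$ decays at rate $N_0$ on $E$, with $N_0$ large in terms of $R$. For $w\in W$, $v\in E$ and $|\re\lambda|<R$, the integral
$$\langle\Phi_\lambda(w),v\rangle:=\int_A\int_Ua^\lambda\,\langle w,\pi(au)v\rangle\,du\,da$$
converges absolutely. It is continuous in $v$ and holomorphic in $\lambda$. The map $\Phi_\lambda:W\to E^*$ commutes with $M$. Its image is fixed by $U$, and $A$ acts on it by a fixed shift of $\lambda$. So for $E=\pi$ we obtain a family.

Suppose that all the $\Phi_\lambda$ vanish on a closed $H$-stable subspace $E'\subset E$. Let $w\in W$ and $v\in E'$, and put $f(h):=\langle w,\pi(h)v\rangle$. For large $N_0$ we have $f\in L^1(H)\cap L^2(H)$. For $\varphi\in I_{\delta,\lambda}$ and $k'\in K_H$, the Iwasawa decomposition gives
$$(I_{\delta,\lambda}(f)\varphi)(k')=\int_{K_H}\int_M\langle\Phi_\lambda(m^{-1}k'w),\pi(k)v\rangle\,\delta(m)\varphi(k)\,dm\,dk=0.$$
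Hence $f$ acts by zero in the tempered representations considered above. It acts by zero in all other irreducible tempered representations because of its left $K_H$-types. By the Plancherel theorem $f=0$. So $W$ vanishes on $E'$, which proves (i).

For (ii), note that $\Ann_{\fz(\fh)}(W)$ kills the image of $\Phi_\lambda$. On each $M$-isotypic part of this image, $\fz(\fh)$ acts by a character $\chi_{\delta,\lambda}$, and the map $\lambda\mapsto\chi_{\delta,\lambda}$ is finite. As $d_\fh(W)<n$, we get $\Phi_\lambda=0$ for generic $\lambda$, and hence for all $\lambda$. Now take $E'=E$ above.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fam}}
We argue by induction on $n$, for all $G$, $H$ and $\pi$ at once. If $r>n$, no families are needed, by Lemma \ref{lem:d}(iii). If $n=r=0$, then $H$ is compact and the inclusion $W\to\pi^*$ is the required family. So assume $n\ge1$ and $r\le n$.

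Choose $N_0$ by Lemma \ref{lem:Four} for the $K_H$-types of $W$, and then $N$ by Lemma \ref{lem:decay}. For $\nu\in S$ put $W_\nu:=W^{\nu,N}$. Write the centralizer of $\nu$ in $\fh$ as an orthogonal sum $\fh_\nu\oplus\C\nu$, and let $H_\nu\subset L$ be the connected subgroup corresponding to $\fh_\nu$. It is closed and stable under the Cartan involution, and it has split rank $n-1$.

By Lemma \ref{lem:asymp}, $W_\nu$ is a $K_{H_\nu}$-stable space of $K_L$-finite functionals on $\pi_\nu$. It is killed by a power of $\fv:=\bar\fu\cap\fh$ and by a polynomial $p(\nu)\neq0$. So Lemma \ref{lem:d}(iv) gives
\begin{equation}\label{=d}
d_\fh(W_\nu|_E)=d_{\fh_\nu}(W_\nu|_E)
\end{equation}
for every closed $H$-stable $E\subset\pi$. For such an $E$ define the ideal
$$I_E:=\bigcap_{\nu\in S}\Ann_{\fz(\fh)}(W_\nu|_E).$$
By Lemmas \ref{lem:asymp}(ii) and \ref{lem:decay}, the space $zW$ decays at rate $N_0$ on $E$ for every $z\in I_E$.

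\begin{enumerate}[{Case} 1.]
\item $r=n$.

By \eqref{=d} and Lemma \ref{lem:d}(iii) for $H_\nu$, we have $\dim\fz(\fh)/I_\pi\le n-1$. Let $z_1,\dots,z_m$ generate $I_\pi$, and take the families that Lemma \ref{lem:Four}(i) attaches to the spaces $z_iW$. If they vanish on $E$, then $I_\pi$ kills $W|_E$. Hence $d_\fh(W|_E)<n$.

\item $r<n$.

The annihilator of $W$ in $\fz(\fh)$ kills $W_\nu$, so $d_{\fh_\nu}(W_\nu)\le r$ by \eqref{=d}. The induction hypothesis, applied to $(L,H_\nu,\pi_\nu,W_\nu,r)$, gives finitely many families on $\pi_\nu$.

Each of them extends to a family on $\pi$, as follows. Let $\Phi'_\lambda:F'\otimes\C_\lambda\to\pi_\nu^*$ be a family for a minimal parabolic subalgebra $\fq'\subset\fh_\nu$. Then $\fq:=\fq'\oplus\C\nu\oplus\fv$ is a minimal parabolic subalgebra of $\fh$. Extend $\lambda$ by $\lambda(\nu)=0$. Since $p(\nu)$ and some power $\fv^k$ kill $\pi_\nu^*$, the map $\Phi'_\lambda$ induces a $\fq$-map $F\otimes\C_\lambda\to\pi^*$, where
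$$F:=\big(\cU(\fv)/\fv^k\cU(\fv)\big)\otimes\big(\C[\nu]/(p)\big)\otimes F'$$
is a finite-dimensional quotient of $\cU(\fq)\otimes_{\cU(\fq')}F'$. The induced map is holomorphic in $\lambda$, and its image contains that of $\Phi'_\lambda$.

We take these extended families, for all $\nu\in S$. Suppose that they vanish on $E$. Then the original ones vanish on the closure of the image of $E$ in $\pi_\nu$, which is $H_\nu$-stable. So $d_{\fh_\nu}(W_\nu|_E)<r$ for all $\nu$, and \eqref{=d} gives $\dim\fz(\fh)/I_E<r$.

For $z\in I_E$, the space $zW$ decays at rate $N_0$ on $E$, and $d_\fh(zW)\le r<n$. By Lemma \ref{lem:Four}(ii) it vanishes on $E$. Thus $I_E$ kills $W|_E$, and $d_\fh(W|_E)<r$. \qed
\end{enumerate}

\section{Representation theory}\label{sec:rep}

We return to the setting of the introduction.

\subsection{Preliminaries}
Put $\mathcal A:=\cU(\fg)^{\bfH}$. For $a,b\in\mathcal A$ and $m\ge1$ define
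$$R_m(a,b):=\sum_{s}\operatorname{sgn}(s)\,(\ad a)^{s(0)}(1)\cdot(\ad a)^{s(1)}(b)\cdots(\ad a)^{s(m)}(b^m)\in\mathcal A,$$
where $s$ runs over the permutations of $\{0,\dots,m\}$. This is a variant of the classical identity of algebraicity for matrices.

\begin{lem}\label{lem:Wr}
\begin{enumerate}[(i)]
\item $R_m(a,b)$ acts by zero on every $\mathcal A$-module of dimension at most $\sqrt m$.
\item Let $a,b$ have orders $\alpha,\beta$ and symbols $f,f'$, and put $D:=m(m+1)/2$. Then $R_m(a,b)$ has order at most $(\alpha+\beta-1)D$. Its symbol in this degree is $1!\,2!\cdots m!\,\{f,f'\}^D$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $M$ be the module. By the Cayley--Hamilton theorem, the operators $(\ad a)^0,\dots,(\ad a)^m$ on $\End M$ are linearly dependent. The image of $R_m(a,b)$ in $\End M$ is an alternating multilinear function of these operators.

(ii) All summands have order at most $(\alpha+\beta-1)D$. The symbol is $\det\big(\partial^j(f'^{\,i})\big)_{0\le i,j\le m}$, where $\partial:=\{f,\cdot\}$. This Wronskian equals $1!\cdots m!\,(\partial f')^D$.
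\end{proof}

\begin{lem}\label{lem:Frob}
Suppose that $\pi|_H$ has finite multiplicities. Then $\Hom_\fq(F,\pi^*)$ is finite-dimensional for every minimal parabolic subalgebra $\fq_0\subset\fh_0$ and every finite-dimensional $\fq$-module $F$.
\end{lem}
\begin{proof}
We may assume that $F$ is irreducible and embeds into $\pi^*$. A finite-dimensional $\fq$-stable subspace of $\pi^*$ is stable under the corresponding connected group $Q^0$, so $F$ is a representation of $Q^0$. By Frobenius reciprocity,
$$\Hom_\fq(F,\pi^*)=\Hom_{Q^0}(\pi,F^*)=\Hom_H(\pi,\Ind_{Q^0}^HF^*).$$
The induced representation lies in $\cM(H)$.
\end{proof}

\subsection{Main results}\label{subsec:main}
The conditions in Theorem \ref{thm:main} do not change when $H$ is replaced by its identity component. The restriction of $\pi$ to the identity component of $G$ is a finite direct sum of irreducible representations, and each condition holds for $\pi$ if and only if it holds for every summand. So in this subsection we assume that $G$ and $H$ are connected.

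\begin{thm}\label{thm:nec}
Let $\pi\in\cM(G)$ be irreducible, and suppose that $\pi|_H$ has finite multiplicities. Then $\{f,f'\}$ vanishes on $\AV(\widetilde\pi)$ for all $f,f'\in S(\fg)^{\bfH}$.
\end{thm}
\begin{proof}
Let $V=\widetilde\pi_K\subset\pi^*$, and let $W\subset V$ be a non-zero finite-dimensional $K$-stable subspace. By Lemma \ref{lem:d}(ii), $d_\fh$ takes a constant value $r\ge0$ on $V\setminus\{0\}$. Take the families that Theorem \ref{thm:fam} attaches to $W$ and $r$. We may assume that $f$ and $f'$ are homogeneous. Let $a,b\in\mathcal A$ have these symbols.

Consider one of the families, say $\Phi_\lambda$ with $\lambda\in\Omega$. The space $\Hom_\fq(F\otimes\C_\lambda,\pi^*)$ is an $\mathcal A$-module, and it is finite-dimensional by Lemma \ref{lem:Frob}. Let $\Omega_k\subset\Omega$ be the set of $\lambda$ for which its dimension is at most $k$. These sets cover $\Omega$. By Baire's theorem, the closure of some $\Omega_k$ has non-empty interior.

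For $m\ge k^2$, Lemma \ref{lem:Wr}(i) gives $R_m(a,b)\Phi_\lambda=0$ for all $\lambda\in\Omega_k$. By holomorphy this holds for all $\lambda\in\Omega$. As there are finitely many families, we can fix $m$ such that $R:=R_m(a,b)$ kills all of them.

Let $R^t\in\mathcal A$ be the image of $R$ under the antipode, and let $E$ be the closure of $R^t\pi$ in $\pi$. Then $E$ is $H$-stable, and all the families vanish on it. Hence $d_\fh(W|_E)<r$. An element $z\in\fz(\fh)$ kills $w|_E$ if and only if it kills $Rw$. So $d_\fh(RW)<r$. Since $RW\subset V$, the choice of $r$ forces $RW=0$.

Filter $V$ by $\cU_j(\fg)W$. The symbol of $R$ kills the generating subspace $W$ of $\gr V$, and therefore kills $\gr V$. By Lemma \ref{lem:Wr}(ii), a power of $\{f,f'\}$ vanishes on $\AV(\widetilde\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(\ref{it:Pois})$\Rightarrow$(\ref{it:AV}) is Lemma \ref{lem:Pois}.

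(\ref{it:AV})$\Rightarrow$(\ref{it:fg}): Let $S(\fh)^{\bfH}_+$ be the ideal of invariants without constant term. The module $\gr\pi_K/S(\fh)^{\bfH}_+\gr\pi_K$ is supported on the elements of $\AV(\pi)$ with nilpotent restriction. By Lemma \ref{lem:isot} its $K_H$-isotypic components are finite-dimensional. By the graded Nakayama lemma, each isotypic component of $\gr\pi_K$ is finitely generated over $S(\fh)^{\bfH}=\gr\fz(\fh)$. This gives (\ref{it:fg}).

(\ref{it:fg})$\Rightarrow$(\ref{it:alg}): We may assume that $\tau$ is irreducible. Let $\sigma$ be a $K_H$-type of $\tau$, and let $\mathfrak m\subset\fz(\fh)$ be the kernel of its infinitesimal character. A non-zero map $\pi_K\to\tau_{K_H}$ is onto, so it is non-zero on the isotypic component $\pi_K(\sigma)$. This gives an embedding
\begin{equation}\label{=emb}
\Hom_{\fh,K_H}(\pi_K,\tau_{K_H})\hookrightarrow\Hom\big(\pi_K(\sigma)/\mathfrak m\,\pi_K(\sigma),\ \tau(\sigma)\big),
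\end{equation}
and the right-hand side is finite-dimensional.

(\ref{it:alg})$\Rightarrow$(\ref{it:fin}) holds because $\pi_K$ is dense in $\pi$.

(\ref{it:fin})$\Rightarrow$(\ref{it:Pois}): By Theorem \ref{thm:nec}, $\widetilde\pi$ satisfies (\ref{it:Pois}). By the implications already proved, $\widetilde\pi$ satisfies (\ref{it:fin}). Now apply Theorem \ref{thm:nec} to $\widetilde\pi$.

(\ref{it:AV})$\Leftrightarrow$(\ref{it:WF}): For linear $G$, Schmid and Vilonen \cite{SV} proved that $\WF(\pi)$ and $\AV(\pi)$ match under the Kostant--Sekiguchi correspondence. Apply Proposition \ref{prop:KS}(ii).
\end{proof}

\subsection{Applications}\label{subsec:app}
\begin{lem}\label{lem:Kosz}
Let $\pi\in\cM(G)$, and suppose that $\AV(\pi)\cap\fh^\perp$ consists of $H$-unstable elements. Then $\mathrm H_j(\fh,K_H;\pi_K\otimes F)$ is finite-dimensional for every finite-dimensional $(\fh,K_H)$-module $F$ and every $j$.
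\end{lem}
\begin{proof}
This homology is computed by the complex $(\Lambda^\bullet\fs_H\otimes\pi_K\otimes F)^{K_H}$. The filtration of $\pi_K$ induces a filtration of the complex. The associated graded complex is the $K_H$-invariant part of the Koszul complex of $\fs_H$ on $\gr\pi_K\otimes F$. The Koszul homology is a finitely generated $S(\fs)$-module supported on $\AV(\pi)\cap\fh^\perp$. By Lemma \ref{lem:isot} its $K_H$-invariant part is finite-dimensional.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
(i) The statement on $\widetilde\pi$ was obtained in the proof of Theorem \ref{thm:main}. Condition (\ref{it:AV}) passes to subsets, so it holds for all irreducible constituents of $\pi'$.

(ii) In \eqref{=emb}, the dimension of the quotient is at most the number of generators of $\pi_K(\sigma)$ over $\fz(\fh)$. By the subquotient theorem, $\dim\tau(\sigma)\le(\dim\sigma)^2$.

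(iii) The $\Ext$ space is dual to $\mathrm H_j(\fh,K_H;\pi_K\otimes\widetilde\tau_{K_H})$. Since $\AV(\pi)$ is $H$-proper, Lemma \ref{lem:Kosz} applies to $\pi\boxtimes\widetilde\tau$ and the diagonal subgroup $H\subset G\times H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
We may assume that $\pi$ is irreducible. By Lemma \ref{lem:orb}, $\WF(\pi)\cap\fh^\perp$ consists of $H$-unstable elements. By \cite{SV} and Proposition \ref{prop:KS}(i), so does $\AV(\pi)\cap\fh^\perp$. The space $\Hom_H(\pi,F)$ embeds into the dual of $\mathrm H_0(\fh,K_H;\pi_K\otimes F^*)$, which is finite-dimensional by Lemma \ref{lem:Kosz}. Finally, $\Hom_G(\Sc(G/H),\pi)\cong\Hom_H(\widetilde\pi,\C)$, and $\WF(\widetilde\pi)=-\WF(\pi)\subset\Xi_P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deg}]
(i)$\Rightarrow$(ii): A minimal parabolic subgroup has finitely many orbits on the real points of a real spherical variety \cite{KK}. Apply this to the $\bfH$-variety $\bfG/\mathbf P$.

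(ii)$\Rightarrow$(iii): The group $H$ has finitely many orbits on $G/P\times H/Q$, and $\Xi_Q$ is the whole nilpotent cone of $\fh_0$. Lemma \ref{lem:orb}, applied to $H\subset G\times H$, shows that $\Xi_P$ is $H$-proper. Now apply Theorem \ref{thm:main} to the constituents of $\pi$.

(iii)$\Rightarrow$(i): Suppose that there is no open orbit. By Rosenlicht's theorem there is a non-constant real $\mathbf Q$-invariant rational function on $\bfG/\mathbf P$. Apply \cite[\S3]{KK} to the action of $\mathbf Q\times\mathbb G_m$ on an affine cone over $\bfG/\mathbf P$. It shows that this function is a ratio $f_1/f_2$ of two $\mathbf Q$-semi-invariant sections of one equivariant line bundle, with the same weight.

The continuous sections $|f_1|^s|f_2|^{1-s}$, for $0<s<1$, are linearly independent. They define functionals on a single representation $\Ind_P^G\chi$, and they all transform under $Q$ by the same character. This contradicts Lemma \ref{lem:Frob}.

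For the last assertion, suppose that one irreducible $\pi$ with $\WF(\pi)=\Xi_P$ has finite multiplicities. By Theorem \ref{thm:main}, $\Xi_P$ is $H$-proper. A second application of the same theorem gives (iii).
\end{proof}

\end{document}
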